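\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\En}{\mathcal E}
\newcommand{\D}{\mathsf D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[Height fluctuations for square ice]{Gaussian free field fluctuations in the rough region of square ice on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Square ice is the six-vertex model with equal weights. It has $\Delta=1/2$, so it is not a free-fermion model, and with domain wall boundary conditions it gives uniformly random alternating sign matrices. We consider square ice on an arbitrary domain with arbitrary fixed boundary conditions. We show that inside the rough region the height function, centered by its conditional mean given the surrounding heights, converges without normalization to a Gaussian free field whose coefficients depend only on the local slope of the limit shape. This holds on the macroscopic scale and on every mesoscopic scale. It is an interior form of the Kenyon--Okounkov conjecture for this model. The main tool is an identity which turns the tower moves of Luby, Randall and Sinclair into an electrical network. No formula for a partition function is used.
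\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A configuration of the six-vertex model orients the edges of a piece of the square lattice so that two arrows enter and two arrows leave each vertex. The model has three weights $a,b,c$, and its behavior is governed by $\Delta=(a^2+b^2-c^2)/(2ab)$. The uniform measure, for which $\Delta=1/2$, is called \emph{square ice}. With domain wall boundary conditions its configurations are the \emph{alternating sign matrices} (ASMs), and other boundary conditions give gog trapezoids or monotone triangles with a prescribed bottom row. Every configuration is encoded by a height function. This paper is about the fluctuations of that function on a large domain of arbitrary shape.

What to expect is suggested by domino and lozenge tilings, which are free-fermion models. Their height functions concentrate near a limit shape with \emph{frozen} and \emph{rough} regions. The interface between these regions is described by the Airy process. Inside the rough region, Kenyon and Okounkov \cite{KO07} predicted that the height function fluctuates like a Gaussian free field (GFF), in a geometry determined by the slope of the limit shape. This has been proved for many domains; see for example \cite{Ken01,Ken08,CJY15}, and \cite{Hua26} for lozenge tilings of polygons.

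For ASMs, the interface is by now well understood. Aggarwal \cite{Agg20} established the arctic curve. Ayyer, Chhita and Johansson \cite{ACJ23} proved that the maximum of the top path has GOE Tracy--Widom fluctuations, and conjectured that the path converges to the Airy process. The one-point statement has been proved by Li \cite{Li26} and the convergence of the paths by Liao \cite{Lia26}. Bufetov and Obukhov \cite{BO26} have computed the limit shape. All of these works use exact formulas which are tied to the boundary conditions.

Less is known in the rough region. At zero slope, the variance of square ice is logarithmic \cite{DHLRR19}, and convergence of the six-vertex model to the GFF has recently been established \cite{DKLM26,OAI26,ADHLM26}. Tilted states close to the free-fermion point were treated in \cite{GMT20}. These results do not apply to square ice near a curved limit shape, where the slope changes from point to point and the measure has no symmetry.

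In this paper we make no assumption on the domain or on the boundary conditions. We take a subregion of the rough region, and subtract from the height function its conditional mean given the heights outside the subregion. We prove that what remains converges to a GFF, multiplied by a deterministic function. The coefficients depend on the domain only through the slope of the limit shape. If the subregion is mesoscopic, of any size between the lattice scale and the size of the domain, the limit is the usual GFF up to a linear change of variables and a constant factor. This falls short of the full Kenyon--Okounkov conjecture in two respects. We do not control the conditional mean, and we obtain the coefficients from a variational formula which we do not identify with the Hessian of the surface tension.

The proof starts from the tower moves, which Luby, Randall and Sinclair \cite{LRS01} introduced in order to sample square ice. We show that the variance of any function of the heights is an energy in an electrical network whose nodes are these moves. This is a discrete Bochner identity in the spirit of \cite{BCDP06}. It plays the role that the Helffer--Sj\"ostrand representation \cite{HS94} plays for real-valued fields, and we then follow the idea of \cite{NS97,GOS01} of homogenizing the network. Our network degenerates wherever the configuration is nearly frozen. We therefore need a local law, which says that the slope is preserved down to the lattice scale. For lozenge tilings such a law is due to Aggarwal \cite{Agg23}. The proof given here uses no smoothness of the surface tension. It combines a quantitative form of Sheffield's cluster swapping \cite{She05} with a count of critical points, a planar technique used in \cite{Ale87,DS10}.

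Section~\ref{sec:form} contains the precise statement and a plan of the proof.

\section{Formulations and the main result}\label{sec:form}

We introduce height functions in Section~\ref{sub:height} and the limiting field in Section~\ref{sub:gff}. The theorem is stated in Section~\ref{sub:main}.

\subsection{Height functions}\label{sub:height}

\begin{defn}
A \emph{height function} is a map $h:\Z^2\to\Z$ such that $h(x+\mathbf e_i)-h(x)\in\{0,1\}$ for all $x\in\Z^2$ and $i\in\{1,2\}$.
\end{defn}

The six possible patterns of increments around a unit square are the six vertex types. For a finite set $\Lambda\subset\Z^2$ and a height function $b$, let $\Omega(\Lambda,b)$ be the set of height functions equal to $b$ outside $\Lambda$. \emph{Square ice} is the uniform measure on $\Omega(\Lambda,b)$. For example, the corner sums $h(i,j)=\sum_{r\le i,\,s\le j}a_{r,s}$ identify the ASMs of order $n$ with such a set for $\Lambda=\{1,\dots,n-1\}^2$. Gog trapezoids are obtained by freezing a triangle in one corner.

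A measure on height functions modulo constants is \emph{Gibbs} if, given the heights outside a finite set, the heights inside are uniformly distributed. The \emph{slope} of a translation invariant measure is its vector of mean increments. We use the following result.

\begin{thm}[Sheffield {\cite[Chapters 6 and 9]{She05}}]\label{thm:shef}
For each $p\in(0,1)^2$ there is exactly one translation invariant ergodic Gibbs measure $\mu_p$ of slope $p$.
\end{thm}

Write $B_R=[-R,R]^2$. Let $\Lambda_n\subset B_{C_0n}\cap\Z^2$ be any sets and let $b_n$ be any height functions with $b_n(0)=0$. From now on $h$ is uniform in $\Omega(\Lambda_n,b_n)$. Let $\mathcal D\subset\R^2$ be an open set such that, for every compact $K\subset\mathcal D$, the lattice points of $nK$ lie in $\Lambda_n$ for large $n$. We suppose that
\begin{equation}\label{eq:shape}
n^{-1}\E\, h(\lfloor nx\rfloor)\longrightarrow h^*(x),\qquad x\in\mathcal D.
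\end{equation}
This always holds along a subsequence. For ASMs, $h^*$ is the function found in \cite{BO26}.

\begin{defn}
The \emph{rough region} $\mathcal L$ is the set of points of $\mathcal D$ having a neighborhood on which $\nabla h^*$ lies almost everywhere in a compact subset of $(0,1)^2$.
\end{defn}

We will see in Section~\ref{sub:reg} that $\mathcal L$ contains every point at which $h^*$ is differentiable with gradient in $(0,1)^2$.

\subsection{The Gaussian free field}\label{sub:gff}

Let $U\subset\R^2$ be a bounded open set with Lipschitz boundary. Let $\mathbf a(x)$ be a measurable field of symmetric matrices on $U$, bounded and uniformly positive definite. The \emph{Gaussian free field} on $U$ with coefficient $\mathbf a$ is the centered Gaussian process $\Gamma(f)$, linear in $f\in L^2(U)$, with
\begin{equation}\label{eq:gff}
\operatorname{Var}\Gamma(f)=\sup_{\varphi\in H^1_0(U)}\Big(2\int_Uf\varphi-\int_U\nabla\varphi\cdot\mathbf a\nabla\varphi\Big).
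\end{equation}
Its covariance is the Dirichlet Green function of $-\Div\mathbf a\nabla$.

\subsection{Statement of the main result}\label{sub:main}

We look at $h$ in a window $z_n+NU$, where $z_n\in\Z^2$ and $N=N_n$. There are two cases.
\begin{itemize}
\item \emph{Macroscopic windows.} Here $N=n$, $z_n=0$ and $\overline U\subset\mathcal L$. We put $p(x)=\nabla h^*(x)$.
\item \emph{Mesoscopic windows.} Here $N\to\infty$, $N/n\to0$ and $z_n/n\to z\in\mathcal D$, where $h^*$ is differentiable at $z$ with gradient in $(0,1)^2$. We put $p(x)=\nabla h^*(z)$ for all $x$.
\end{itemize}
Let $\mathcal F_n$ be generated by the heights outside the window. For $\zeta\in C(\overline U)$, define
\begin{equation}
X_n(\zeta)=\frac1{N^2}\sum_{x\in\Z^2\cap NU}\zeta\Big(\frac xN\Big)\Big(h(z_n+x)-\E\big[h(z_n+x)\mid\mathcal F_n\big]\Big).
\end{equation}
In \eqref{eq:vA} below we define, from $\mu_p$ alone, a number $v(p)>0$ and a positive definite matrix $A(p)$.

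\begin{thm}\label{thm:main}
Let $\Gamma$ be the Gaussian free field on $U$ with coefficient $A(p(x))$. In both cases,
\begin{equation}
X_n(\zeta)\longrightarrow\Gamma\big(v(p(\cdot))\,\zeta\big)
\end{equation}
in distribution, jointly for any finite number of $\zeta\in C(\overline U)$, and the covariances converge. Moreover, the conditional law given $\mathcal F_n$ converges in probability to the same limit.
\end{thm}

The last assertion says that the limiting field is independent of everything outside the window. In a mesoscopic window, the limit is the GFF with the constant coefficient $A(p)/v(p)^2$. The theorem applies in particular to ASMs, to gog trapezoids and to monotone triangles with any bottom row.

The theorem says nothing about the fluctuations of $\E[h\mid\mathcal F_n]$, which depend on the behavior near $\partial\mathcal L$. Let $\sigma$ be the surface tension, recalled in Section~\ref{sub:count}. The complete analogue of the prediction in \cite{KO07} is the following, which we do not prove.

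\begin{conj}
We have $A=v^2\,\nabla^2\sigma$. For simply connected domains, $h-\E h$ converges to the Gaussian free field on $\mathcal L$ with coefficient $\nabla^2\sigma(\nabla h^*)$.
\end{conj}

The plan is as follows. In Section~\ref{sec:towers} we construct the network and state the local law, Theorem~\ref{thm:local}. In Section~\ref{sec:gff} we prove Theorem~\ref{thm:main} assuming the local law. The local law is proved in Section~\ref{sec:local}. Throughout, $C$ and $c$ are positive constants which do not depend on $n$ and may change from line to line.

\section{Square ice and towers}\label{sec:towers}

We will use three standard facts; compare \cite{CEP96,She05}. A \emph{profile} is a Lipschitz function on $\R^2$ or on a square with gradient in $[0,1]^2$. It has \emph{slack} $\varepsilon$ if its gradient is in $[\varepsilon,1-\varepsilon]^2$. Height functions are profiles by bilinear interpolation, and the integer part of a profile is a height function. Put $\|x\|_+=\max(x_1,0)+\max(x_2,0)$.
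\begin{itemize}
\item \emph{Extension.} An integer-valued function on a subset of $\Z^2$ extends to a height function if and only if $h(y)-h(x)\le\|y-x\|_+$ on that subset. The largest extension is $\min_x(h(x)+\|\cdot-x\|_+)$. In particular, height functions which lie within $t$ of a profile with slack $\varepsilon$, on sets at mutual distance at least $2t/\varepsilon$, have a common extension.
\item \emph{Monotonicity.} If two boundary conditions differ by at most $t$ next to $\Lambda$, the two measures can be coupled so that the heights in $\Lambda$ differ by at most $t$.
\item \emph{Concentration.} If $x$ is at distance $\ell$ from a site whose height is fixed, then $\PP[|h(x)-\E h(x)|>t]\le2e^{-ct^2/\ell}$.
\end{itemize}

\subsection{Towers}\label{sub:towers}

The function $\hat h(x)=2h(x)-x_1-x_2$ changes by $\pm1$ along each edge. A neighbor $y$ of $x$ is \emph{lower} if $\hat h(y)<\hat h(x)$, and $d(x)=d_h(x)$ is the number of lower neighbors of $x$. Observe that $h+\one_T$ is a height function exactly when $T$ contains the lower neighbors of all its sites.

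A \emph{monotone segment} is a horizontal or vertical segment of sites, possibly a single site, along which $\hat h$ is monotone. We may change $b_n$ far from $\Lambda_n$ so that $\hat b_n$ takes only two values outside $B_{Cn}$: take the largest extension from a box containing $\Lambda_n$ and its neighbors, and truncate it. Then all monotone segments have length $O(n)$.

\begin{defn}
A \emph{move} is a pair $e=(e^-,e^+)$ of height functions with $e^+=e^-+\one_T$, where $T=T_e$ is a monotone segment, called the \emph{tower} of $e$. The \emph{top} $x_e$ and the \emph{bottom} of the tower are the sites where $\hat h$ is largest and smallest. We put $|e|=|T_e|$, and $w_e=2$ if $|e|=1$ and $w_e=1$ otherwise.
\end{defn}

Suppose that $y$ has exactly one lower neighbor $y'$. The two sites beside $y'$ are adjacent to higher neighbors of $y$, so they are higher than $y'$. Hence $d(y')\le1$, and a lower neighbor of $y'$ can only lie straight ahead. It follows that each site with $d(y)\le1$ is the top of exactly one move with $e^-=h$. By the symmetry $\hat h\mapsto-\hat h$, each site with $d(y)\ge3$ is the bottom of exactly one move with $e^+=h$. We call these sites \emph{active} and denote the move by $e(h,y)$. Every move incident to $h$ arises in this way, and
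\begin{equation}\label{eq:weight}
w_{e(h,y)}=|d(y)-2|.
\end{equation}

Now let $d(y)=2$. If the two lower neighbors are opposite, then all four neighbors of $y$ are active. Otherwise we call $y$ \emph{frozen}. There are four types of frozen sites, and adjacent frozen sites have the same type. Reflections of $\hat h$ permute the types, and one type consists of the sites where $h$ takes the same value as at the four neighbors. A circuit of sites of this type encloses only such sites, because $h$ is monotone. Thus a nearest-neighbor cluster of inactive sites is either a single site or a frozen cluster of one type without holes.

\subsection{An electrical network}\label{sub:net}

Two distinct moves incident to $h$ \emph{commute} if their towers are at graph distance at least $2$. Otherwise they \emph{overlap} if both go up or both go down from $h$, and they \emph{conflict} if they go in opposite directions.

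Two overlapping upward towers have the same bottom $x$. Either they are nested, or they are $\{x\}\cup I$ and $\{x\}\cup J$ for nonempty segments $I,J$ leaving $x$ in different directions. We accordingly group moves into \emph{cells} of four kinds. For a function $\psi$ on moves, we attach to each cell a quadratic form $q^0$, a linear form $\gamma$ and a number $\lambda$. We abbreviate $\psi_i=\psi(e_i)$ and $w_i=w_{e_i}$.

A \emph{square} consists of the four moves obtained by performing two commuting upward moves $e,e'$ in either order. Let $\alpha$ be the change of $\psi(e)$ when $e'$ is performed first, and let $\beta$ be the change of $\psi(e')$ when $e$ is performed first. Put
\[
q^0=2w_ew_{e'}\alpha\beta,\qquad\gamma=|e|\alpha-|e'|\beta,\qquad\lambda=\frac{w_ew_{e'}}{|e||e'|}.
\]

A \emph{triangle} consists of two consecutive moves $e_1,e_2$, of lengths $a,b$, whose composition is a move $e_3$. Put
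\begin{gather*}
q^0=w_1w_2(\psi_1-\psi_2)^2-w_1(\psi_1-\psi_3)^2-w_2(\psi_2-\psi_3)^2,\\
\gamma=a\psi_1+b\psi_2-(a+b)\psi_3,\qquad\lambda=\frac{w_1w_2}{ab}.
\end{gather*}

A \emph{kite} consists of the two ways of raising a set $\{x\}\cup I\cup J$ as above. One way is $e_1,e_2$ with towers $\{x\}\cup I,\,J$, and the other is $e_3,e_4$ with towers $\{x\}\cup J,\,I$. The images of these cells under $\hat h\mapsto-\hat h$ are also called kites. With $a=|I|$ and $b=|J|$, put
\begin{gather*}
q^0=w_2(\psi_1-\psi_2)^2+w_4(\psi_3-\psi_4)^2-(\psi_1-\psi_3)^2,\\
\gamma=(a+1)\psi_1+b\psi_2-(b+1)\psi_3-a\psi_4,\qquad\lambda=\frac1{(a+1)(b+1)}.
\end{gather*}

Every overlapping pair lies in exactly one triangle or kite. Every conflicting pair lies in at most one, since the cell is determined by the shape of $\hat h$ on the union of the two towers. Each remaining conflicting pair $e_1,e_2$ is a cell by itself, with $q^0=w_1w_2(\psi_1-\psi_2)^2$ and $\gamma=0$.

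For every cell let $q=q^0+\lambda\gamma^2$. When $\sum\gamma_i=0$ we have $(\sum\gamma_i\psi_i)^2=-\sum_{i<j}\gamma_i\gamma_j(\psi_i-\psi_j)^2$. This shows that $q=\sum c_{ij}(\psi_i-\psi_j)^2$ with \emph{nonnegative} conductances. For a square,
\begin{equation}\label{eq:square}
q=w_ew_{e'}\Big(\frac{|e|}{|e'|}\alpha^2+\frac{|e'|}{|e|}\beta^2\Big).
\end{equation}
For a triangle, the nonzero conductances are
\[
c_{13}=w_1\Big(w_2\frac{a+b}b-1\Big),\qquad c_{23}=w_2\Big(w_1\frac{a+b}a-1\Big).
\]
For a kite they are
\begin{gather*}
c_{12}=w_2-\frac b{b+1},\qquad c_{34}=w_4-\frac a{a+1},\\
c_{14}=\frac a{b+1},\qquad c_{23}=\frac b{a+1},\qquad c_{24}=\frac{ab}{(a+1)(b+1)}.
\end{gather*}
If the towers of the cell cover $m$ sites, all these conductances lie between $1/m$ and $4m$. A pair of moves with positive conductance is a \emph{link}. Links which do not come from squares are called \emph{short}.

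Fix $\Omega=\Omega(\Lambda,b)$. A move is \emph{inner} if both its ends are in $\Omega$, and a cell is inner if all its moves are. For $\psi$ vanishing off the inner moves, define
\begin{gather}
\D\psi(h)=\sum_{e:\,e^+=h}w_e\psi(e)-\sum_{e:\,e^-=h}w_e\psi(e),\\
\Q(\psi)=\frac1{|\Omega|}\Big(\sum_{\text{inner cells}}q(\psi)+\sum_{\text{other cells}}q^0(\psi)\Big).\label{eq:Q}
\end{gather}
Since the measure is uniform, for every function $F$ we have
\begin{equation}\label{eq:parts}
\E[F\,\D\psi]=\E\sum_{e:\,e^-=h}w_e\psi(e)\big(F(e^+)-F(e^-)\big).
\end{equation}
We call $\psi$ a \emph{gradient} if $\psi(e)=(f(e^+)-f(e^-))/|e|$ on inner moves, for some $f:\Omega\to\R$.

\begin{prop}\label{prop:bochner}
Every term in \eqref{eq:Q} is nonnegative. We have $\E(\D\psi)^2\le\Q(\psi)$, with equality if $\psi$ is a gradient. Every function of mean zero on $\Omega$ equals $\D\psi$ for a gradient $\psi$.
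\end{prop}

\begin{proof}
Expand $\sum_h\D\psi(h)^2$ as a sum over pairs of moves with a common end. The commuting pairs at the four corners of a square add up to its $q^0$. The other terms form a quadratic form $\sum M(e,e')\psi(e)\psi(e')$. Here $M(e,e)=2w_e^2$, and $M(e,e')$ is $w_ew_{e'}$ for overlapping pairs and $-w_ew_{e'}$ for conflicting pairs.

The rows of $M$ sum to zero. Indeed, a tower at distance at least $2$ from $T_e$ can be moved at $e^+$ if and only if it can be moved at $e^-$. So by \eqref{eq:weight},
\[
\sum_{e'}M(e,e')=w_e\sum_y\big(d_{e^+}(y)-d_{e^-}(y)\big)=0,
\]
because each edge of $\Z^2$ contributes exactly $1$ to $\sum_yd(y)$. The quadratic form is therefore $-\sum M(e,e')(\psi(e)-\psi(e'))^2$, summed over unordered pairs. Thus $\sum_h\D\psi(h)^2$ is the sum of $q^0$ over all cells. For a gradient, $\gamma=0$ on every inner cell. This proves the second assertion.

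Consider a cell which is not inner. For a square, $\alpha\beta=0$. For a triangle, $\psi_3=0$ and at most one of $\psi_1,\psi_2$ is nonzero, so $q^0$ is $w_1(w_2-1)\psi_1^2$ or $w_2(w_1-1)\psi_2^2$. For a kite, the negative term vanishes unless $e_1$ or $e_3$ is inner. If $e_1$ is inner then $J\not\subset\Lambda$, so $\psi_2=\psi_3=0$ and $q^0\ge(w_2-1)\psi_1^2$. The case of $e_3$ is symmetric. This proves the first assertion.

Finally, $f\mapsto\D\psi$ is a weighted graph Laplacian on $\Omega$, and $\Omega$ is connected by moves of length one.
\end{proof}

We write $\psi(h,y)=\psi(e(h,y))$ for active $y$.

\begin{lem}\label{lem:link}
Let $h\in\Omega$, and let $y,y'$ be active sites which are adjacent or diagonally adjacent. Then $(\psi(h,y)-\psi(h,y'))^2$ is at most $Cm$ times the sum of the terms of \eqref{eq:Q}, without the factor $1/|\Omega|$, belonging to at most four cells. Each of these cells contains a move $e(\tilde h,z)$, where $z$ is within distance $2$ of $y$ and $\tilde h$ is an end of $e(h,y)$ or $e(h,y')$. Here $m$ is the largest number of sites covered by one of the cells.
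\end{lem}

\begin{proof}
Let $y,y'$ be adjacent. Then their towers are nested and differ by one site, or their moves conflict. If the cell of this pair is inner, the claim follows from the lower bound on the conductances. Suppose that it is not inner. For nested towers, the extra site is a tower of weight $2$. For a conflict in a triangle, the adjacency of $y$ and $y'$ forces $a=b=1$. For a conflict $e_1,e_2$ in a kite, it forces $b=1$. In each case the expressions in the previous proof give $q^0\ge(\psi(h,y)-\psi(h,y'))^2$.

Let $y,y'$ be diagonally adjacent. We may assume that both their common neighbors are inactive, and that $e=e(h,y)$ is inner. The two towers then point away from each other, so the moves commute. Let $\tilde h$ be the other end of $e$. A common neighbor $z$ is active in $\tilde h$. Now compare successively
\[
\psi(h,y),\quad\psi(\tilde h,y),\quad\psi(\tilde h,z),\quad\psi(\tilde h,y'),\quad\psi(h,y').
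\]
The first two moves are equal or lie in an inner triangle. The next two steps are between adjacent sites. The last two moves are opposite sides of a square, and both values are zero if this square is not inner.
\end{proof}

\subsection{Regularity in the rough region}\label{sub:reg}

Let $K\subset\R^2$ be compact and convex. We say that $f$ is \emph{$(K,t)$-flat} on a set if
\[
f(x)-f(y)\le\max_{p\in K}p\cdot(x-y)+t
\]
for all $x,y$ in that set. The following local law is proved in Section~\ref{sec:local}.

\begin{thm}\label{thm:local}
Let $\varepsilon_0,\delta>0$. There are $\varepsilon,C>0$ with the following property. Let $K\subset[\varepsilon_0,1-\varepsilon_0]^2$ be compact and convex, and let $h$ be square ice on a set containing $B_R\cap\Z^2$, with any boundary condition. Then for $1\le\ell\le R$,
\[
\PP\big[h\text{ is $(K,\varepsilon R)$-flat on $B_R$ but not $(K,\delta\ell)$-flat on $B_\ell$}\big]\le Ce^{-\ell}.
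\]
\end{thm}

We return to Theorem~\ref{thm:main}. Translate so that $z_n=0$, and put $\Lambda=\Z^2\cap NU$. By \eqref{eq:shape} and concentration, $h$ is within $\varepsilon n$ of the rescaled limit shape near $\Lambda$, except with probability $Ce^{-cn}$. Theorem~\ref{thm:local} thus gives a compact convex $K\subset(0,1)^2$ such that, for every $\delta>0$,
\begin{equation}\label{eq:flat}
\PP\big[h\text{ is not $(K,\delta\ell)$-flat on }x+B_\ell\big]\le C_\delta e^{-c_\delta\ell}
\end{equation}
whenever $\dist(x,\Lambda)\le cn$ and $\ell\le cn$. Near a point where $h^*$ is differentiable with gradient $p\in(0,1)^2$, the same argument gives \eqref{eq:flat} with $K=\{p\}$, in a macroscopic neighborhood which depends on $\delta$. Taking $\ell$ proportional to $n$ shows that such a point lies in $\mathcal L$. Letting $R\to\infty$ in Theorem~\ref{thm:local} shows that $\mu_p$ also satisfies \eqref{eq:flat}.

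\begin{lem}\label{lem:stat}
Let $x$ be uniform in $\Lambda$. The pair formed by $x/N$ and the increments of $h(x+\cdot)$ converges in law to $|U|^{-1}dx\,\mu_{p(x)}$.
\end{lem}

\begin{proof}
Any limit has the form $|U|^{-1}dx\,\nu_x$, where $\nu_x$ is translation invariant and Gibbs for almost every $x$. For almost every $x$, the measure $\nu_x$ satisfies \eqref{eq:flat} with $K=\{p(x)\}$, for all $\delta$ and $\ell$. So all its ergodic components have slope $p(x)$, and Theorem~\ref{thm:shef} applies.
\end{proof}

Fix a large constant $r_0$. Let $\varrho(x)$ be the least power of two $r\ge r_0$ such that all monotone segments and all inactive clusters meeting $x+B_r$ have diameter at most $\sqrt r$. The number, lengths and conductances of the short links at a move $e(h,x)$ are then bounded by a power of $\varrho(x)$.

\begin{lem}\label{lem:moments}
Every moment of $\varrho(x)$ is bounded, uniformly in $n$ and in $x$ within distance $cn$ of $\Lambda$. The same holds under $\mu_p$, locally uniformly in $p$.
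\end{lem}

\begin{proof}
We always have $\varrho\le Cn^2$, and a long monotone segment violates \eqref{eq:flat}. By symmetry it remains to consider the frozen sites around which $h$ is constant. We show, for $r\le cn$, that a path of such sites joins $x$ to the boundary of $x+B_r$ with probability smaller than any power of $1/r$.

Take $x=0$, $k=h(0)$, $\ell=10\lceil\log^2r\rceil$ and $L=\lceil\log^2\ell\rceil$. Let $\Delta_i$ be the diagonal $\{x_1-x_2=i\ell\}$. Let $\mathcal G$ be generated by the heights outside $B_{2r}$ and on $\Delta_i$ for $i\in\Z$. Let $E_i$ be the event that $\Delta_{i+1/2}\cap B_{2r}$ contains no frozen site of our type with height $k$. These events are independent given $\mathcal G$. If $h$ is flat on $B_r$, a path of height $k$ leaving $B_r$ crosses $cr/\ell$ consecutive diagonals, starting from $\Delta_0$. It therefore suffices to show that $\PP[E_i\mid\mathcal G]\ge r^{-1/2}$ whenever $\Delta_i\cap B_r$ contains a site $y_i$ of height $k$, outside an event of superpolynomially small probability.

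Let $Y$ be the part of $\Delta_{i+1/2}$ in $y_i+B_{C\ell}$. By \eqref{eq:flat} and Markov's inequality, we may assume the following. With conditional probability at least $3/4$, the function $h$ is below $k$ at one end of $Y$, above $k$ at the other end, and $(K,\varepsilon\ell/10)$-flat on $y+B_{\ell/10}$ for all $y\in Y$. These boxes avoid the diagonals. By Theorem~\ref{thm:local}, with conditional probability at least $1/2$ the function $h$ is in addition $(K,\delta L)$-flat on every $y+B_L$, for a small fixed $\delta$.

For such an $h$, either $E_i$ holds or $h(y)=k$ for some $y\in Y$. In the second case we can, by extension, change $h$ inside $y+B_L$ so that $h(y+z)=k+z_1+z_2$ for $z\in B_1$. Then $E_i$ holds, since $h$ is monotone along diagonals. This change is at most $C\ell e^{CL^2}$-to-one. Hence $\PP[E_i\mid\mathcal G]\ge c\ell^{-1}e^{-CL^2}\ge r^{-1/2}$.
\end{proof}

We now apply Section~\ref{sub:net} to the window $\Lambda$, conditionally on $\mathcal F_n$. From here on $\Q$ denotes the expectation of \eqref{eq:Q} over the heights outside $\Lambda$. Given $\psi$, put $\Phi(x)=\psi(h,\tilde x)$ for $x\in\Lambda$, where $\tilde x$ is the active site nearest to $x$, with ties broken by a translation invariant rule. Put $\Phi=0$ outside $\Lambda$, and write $\nabla\Phi$ for the lattice gradient.

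\begin{lem}\label{lem:coercive}
We have
\[
N^{-2}\sum_x\E\big[|\Phi(x)|^{3/2}+|N\nabla\Phi(x)|^{3/2}\big]\le C\Q(\psi)^{3/4}.
\]
\end{lem}

\begin{proof}
Let $x\in\Lambda$ and $r=\varrho(x)$. Any two active sites in $x+B_{r/2}$ are joined in $x+B_r$ by a path of active sites with diagonal steps allowed. To see this, take a lattice path and go around each inactive cluster along its outer boundary. If $x$ has a neighbor outside $\Lambda$, then $x+B_{r/2}$ contains an active site outside $\Lambda$, because $\partial U$ is Lipschitz and $r_0$ is large. At that site $\psi(h,\cdot)=0$.

By Lemma~\ref{lem:link}, the squared increments of $\Phi$ at $x$ are thus at most $r^C$ times the sum of the terms of some cells. A given cell is used by at most $r^C$ pairs $(h,x)$ with $\varrho(x)=r$. Hence $\sum_x\E[\varrho(x)^{-C}|\nabla\Phi(x)|^2]\le C\Q(\psi)$. H\"older's inequality and Lemma~\ref{lem:moments} give the bound on $\nabla\Phi$, and the Poincar\'e inequality gives the bound on $\Phi$.
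\end{proof}

\subsection{The coefficients $v$ and $A$}\label{sub:coef}

Let $h$ have law $\mu_p$. Consider the network of all moves between height functions which differ from $h$ at finitely many sites. It is connected, by the proofs of Lemmas~\ref{lem:link} and~\ref{lem:coercive}. Write $c(e,\tilde e)$ for its conductances.

A \emph{cocycle} assigns to $h$, measurably, a function $\psi$ on this network defined up to an additive constant. The assignment must commute with translations and be unchanged when $h$ is modified at finitely many sites. One example is $e\mapsto\xi\cdot x_e$ for $\xi\in\R^2$. Another is a \emph{stationary function}, that is, a function $g(e)$ invariant under translations and under adding constants to the heights. We call $g$ \emph{local} if, for some $R$, it vanishes for $|e|>R$ and depends only on $T_e-x_e$ and on the increments of $e^-$ in $x_e+B_R$.

Let $e_0$ be the upward move from $h$ with top at the origin. Expressions involving $e_0$ are zero when there is no such move. The \emph{energy} of a cocycle is
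\[
\En_p(\psi)=\frac12\,\E\sum_{\tilde e}c(e_0,\tilde e)\big(\psi(e_0)-\psi(\tilde e)\big)^2.
\]
Let $V(y)=w_e|e|$ if $y$ is the top of an upward move $e$, and $V(y)=0$ otherwise. We define
\begin{equation}\label{eq:vA}
v(p)=\E\, V(0),\qquad\xi\cdot A(p)\xi=\inf_{g\text{ local}}\En_p(\xi\cdot x_e+g).
\end{equation}

The measure $\mu_p$ is invariant under translations and under the bijections $h\mapsto h+\one_T$. So in an expected sum over moves or cells, we may change the site and the end at which a term is counted. We refer to this as \emph{mass transport}. For instance, sites with $d=0$ and with $d=4$ have the same density $\pi_0$. It is positive by Lemma~\ref{lem:moments}, and so $v(p)>0$.

For a cocycle, put $\Phi(x)=\psi(h,\tilde x)$ as before. The proof of Lemma~\ref{lem:coercive} gives $\E|\nabla\Phi(0)|^{3/2}\le C\En_p(\psi)^{3/4}$. The cocycles of finite energy thus form a Hilbert space on which the \emph{mean} $\E\nabla\Phi(0)\in\R^2$ is continuous. The mean of $\xi\cdot x_e+g$ is $\xi$. Consequently $c|\xi|^2\le\xi\cdot A(p)\xi\le C|\xi|^2$, locally uniformly in $p$.

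\section{GFF fluctuations for square ice}\label{sec:gff}

In this section we state two asymptotic results on $\Q$, deduce Theorem~\ref{thm:main} from them, and then prove them.

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $\zeta$. Write $X=X_n(\zeta)$, $v=v(p(x))$ and $I(\varphi)=\int_U\nabla\varphi\cdot A(p(x))\nabla\varphi$. Define
\begin{equation}
\tau(\psi)=\frac1{N^2}\sum_{e:\,e^-=h}w_e\psi(e)\sum_{x\in T_e}\zeta\Big(\frac xN\Big).
\end{equation}
By \eqref{eq:parts}, $\E[X\,\D\psi]=\E\tau(\psi)$. Lemmas~\ref{lem:moments} and~\ref{lem:coercive} give
\begin{equation}\label{eq:taubound}
\E|\tau(\psi)|\le CN^{-2}\sum_y\E\big[V(y)|\Phi(y)|\big]\le C\Q(\psi)^{1/2}.
\end{equation}

\begin{prop}\label{prop:lower}
Suppose that $\Q(\psi_n)$ is bounded. Along a subsequence, there is $\varphi\in H^1_0(U)$ such that $\E\tau(\psi_n)\to\int v\zeta\varphi$ and $\liminf\Q(\psi_n)\ge I(\varphi)$.
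\end{prop}

\begin{prop}\label{prop:upper}
Let $\varphi\in C_c^\infty(U)$ and $\varepsilon>0$. There are uniformly bounded functions $\chi_n$ on inner moves such that $\tau(\chi_n)\to\int v\zeta\varphi$ in $L^1$ and $\limsup\Q(\chi_n)\le I(\varphi)+\varepsilon$.
\end{prop}

These are proved in Section~\ref{sub:asym}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s^2=\operatorname{Var}\Gamma(v\zeta)$. By Proposition~\ref{prop:bochner}, $X=\D\psi_n$ for a gradient $\psi_n$, and
\[
\E X^2=\Q(\psi_n)=\E\tau(\psi_n).
\]
This quantity is bounded by \eqref{eq:taubound}. Writing it as $2\E\tau(\psi_n)-\Q(\psi_n)$, we get $\limsup\E X^2\le s^2$ from Proposition~\ref{prop:lower} and \eqref{eq:gff}.

Choose $\varphi\in C_c^\infty(U)$ which attains the supremum in \eqref{eq:gff} up to $\varepsilon$, and take $\chi_n$ from Proposition~\ref{prop:upper}. Then
\[
\E(X-\D\chi_n)^2\le\E X^2-2\E\tau(\chi_n)+\Q(\chi_n)\le\E X^2-s^2+2\varepsilon+o(1).
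\]
Hence $\E X^2\to s^2$ and $\limsup\E(X-\D\chi_n)^2\le2\varepsilon$. It also follows that $\int v\zeta\varphi=\lim\E[X\,\D\chi_n]=s^2+O(\sqrt\varepsilon)$.

Let $Z_n$ be $\mathcal F_n$-measurable with $|Z_n|\le1$, and put $f_n(t)=\E[Z_ne^{itX}]$. A move $e$ changes $X$ by $O(|e|/N^2)$. So \eqref{eq:parts} and Taylor's formula give
\[
\E\big[Z_ne^{itX}\,\D\chi_n\big]=it\,\E\big[Z_ne^{itX}\tau(\chi_n)\big]+O(N^{-2}).
\]
Since $\varepsilon$ is arbitrary, $f_n'(t)=-s^2tf_n(t)+o(1)$, locally uniformly in $t$. Therefore $f_n(t)-e^{-s^2t^2/2}\E Z_n\to0$ for every choice of $Z_n$. This means that $\E[e^{itX}\mid\mathcal F_n]\to e^{-s^2t^2/2}$ in $L^1$. Joint convergence follows by linearity in $\zeta$.
\end{proof}

\subsection{Cocycles}\label{sub:cocycle}

The two propositions match because of the next lemma.

\begin{lem}\label{lem:hodge}
A cocycle of finite energy and mean $\xi$ satisfies $\En_p(\psi)\ge\xi\cdot A(p)\xi$.
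\end{lem}

\begin{proof}
It suffices to show that local functions are dense among the cocycles of mean zero. So let $\psi$ have mean zero and be orthogonal to all local functions. We must show that $\En_p(\psi)=0$. For a move $e'$ commuting with $e$, let $\nabla_{e'}\psi(e)$ be the change of $\psi(e)$ when $e'$ is performed. By \eqref{eq:square}, this link has conductance $w_ew_{e'}|e|/|e'|$.

\emph{Step 1: $\psi$ is orthogonal to every bounded stationary function $g$ of finite energy.} For $|e|\le R/2$, let $g_R(e)$ be the conditional expectation of $g(e)$ given the increments in $x_e+B_R$. Put $g_R(e)=0$ for longer moves. Then $g_R$ is local and $g_R\to g$ boundedly. So the contribution of short links to $\En_p(\psi,g_R)$ converges to the corresponding contribution for $g$.

If $T_{e'}$ lies in the interior of $B_R$, the Gibbs property shows that $\nabla_{e'}g_R(e_0)$ is the conditional expectation of $\nabla_{e'}g(e_0)$ when $|e_0|\le R/2$. These terms converge by Jensen's inequality and martingale convergence. If $T_{e'}$ misses $B_R$, then $\nabla_{e'}g_R(e_0)=0$.

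We are left with the towers which meet $\partial B_R$. Here we use that the dimension is two, as in \cite{HS77}. Average over $R_0\le R\le2R_0$. A tower meets $\partial B_R$ for at most $|e'|$ values of $R$. So the average contribution is at most
\[
\frac C{R_0}\E\sum|e_0||\nabla_{e'}\psi(e_0)|\le\frac C{R_0}\Big(\E\sum\frac{|e_0|}{|e'|}|\nabla_{e'}\psi(e_0)|^2\Big)^{1/2}\Big(\E\sum|e_0||e'|\Big)^{1/2},
\]
where the sums are over the $e'$ whose tower meets $B_{2R_0}\setminus B_{R_0-1}$. The last factor is $O(R_0)$ by Lemma~\ref{lem:moments}. The factor before it tends to zero, since $\psi$ has finite energy. This proves Step 1.

\emph{Step 2: $\psi$ is a weak limit of bounded stationary functions.} Let $k\ge0$ be smooth and supported in $B_1$ with $\int k=1/\pi_0$, and put $k_L=L^{-2}k(\cdot/L)$. Let $\tilde k\ge\one_{B_2}$ be smooth with compact support. Let $\theta:\R\to[0,1]$ be smooth with compact support and equal to $1$ near $v(p)\int\tilde k$. Writing $[\,\cdot\,]_L$ for truncation to $[-L,L]$, define
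\begin{align*}
\Xi(e)&=\theta\Big(L^{-2}\sum_y\tilde k\Big(\frac{y-x_e}L\Big)V(y)\Big),\\
g_L(e)&=\Xi(e)\sum_{y:\,d(y)=0}k_L(y-x_e)\big[\psi(e)-\psi(e^-,y)\big]_L,
\end{align*}
where $V$ and $d$ are evaluated at $e^-$. The function $g_L$ is stationary and $|g_L|\le CL$. We claim that its energy is bounded uniformly in $L$. Along a link $e,\tilde e$, the lower end changes by at most two moves, and $g_L$ changes for three reasons.

First, $\psi(e)$ changes. This contributes at most $C|\psi(e)-\psi(\tilde e)|$.

Second, $\Xi$ and $k_L$ change, and so do the terms with $y$ within distance $1$ of a modified site. For a short link, the effect is a random variable with bounded moments. For the link given by a commuting move $e'$, the effect is $O(\varrho(x_{e'})^C/L)$, and it vanishes unless $|x_{e'}-x_e|\le CL+\varrho(x_{e'})$. By Lemma~\ref{lem:moments}, these changes have bounded energy.

Third, $\psi(e^-,y)$ changes for the other sites $y$. For the link given by $e'$, the square of this effect is at most $C\,\Xi(e)\sum_yk_L(y-x_e)|\nabla_{e'}\psi(h,y)|^2$. We count each term at $y$, by mass transport. The factor $\sum_ek_L(y-x_e)w_e|e|\,\Xi(e)$ which appears is bounded, by the definition of $\Xi$. So the total is at most $C\En_p(\psi)$. For short links, put $Z(e')=\sum_y|\nabla_{e'}\psi(h,y)|^2$, summed over the sites with $d(y)=0$ at distance at least $2$ from $T_{e'}$. Mass transport gives $\E[Z(e_0)/|e_0|]\le C\En_p(\psi)$. The squared effect of one move $e'$ is at most $C\min(L^{-2}Z(e'),L^2)\le CZ(e')^{1/2}$. So the total is at most $C\,\E[\varrho(0)^CZ(e_0)^{1/2}]<\infty$. This proves the claim.

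Since $\nabla\Phi$ is stationary and integrable with mean zero, we have $\E|\Phi(y)-\Phi(0)|=o(|y|)$. Indeed, $\Phi$ differs from its average over a large box by a stationary integrable field, and the gradient of this average is small in $L^1$ by the ergodic theorem. Now fix a link and let $L\to\infty$. With probability tending to one, $\Xi=1$ at both ends and the truncation affects a vanishing fraction of the sites $y$. Also $\sum_{y:\,d(y)=0}k_L(y-x_e)\to1$, and the second and third effects tend to zero in probability. Hence $g_L(e)-g_L(\tilde e)\to\psi(e)-\psi(\tilde e)$ in probability. Together with the claim, this gives weak convergence.

The two steps give $\En_p(\psi)=\lim\En_p(\psi,g_L)=0$.
\end{proof}

\subsection{Asymptotics}\label{sub:asym}

Let $V_L(x)$ be the average of $V$ over the sites of $\lfloor Nx\rfloor+B_L$. Lemmas~\ref{lem:stat} and~\ref{lem:moments} and the ergodic theorem give
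\begin{equation}\label{eq:lln}
\lim_{L\to\infty}\limsup_{n\to\infty}\int_U\E|V_L(x)-v(p(x))|^3\,dx=0.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\Phi_n$ be associated with $\psi_n$. By Lemma~\ref{lem:coercive}, along a subsequence the interpolated functions $\E\Phi_n(N\cdot)$ converge weakly in $W^{1,3/2}(\R^2)$ to a function $\varphi$ vanishing outside $U$. Up to an error which is small in $L^1$, we have $\tau(\psi_n)=N^{-2}\sum_yV(y)\zeta(y/N)\Phi_n(y)$. Replacing $\Phi_n$ by its average over boxes of size $L$ costs $O(L/N)$, again by Lemma~\ref{lem:coercive}. Moving the average onto $V$ and using \eqref{eq:lln}, we obtain $\E\tau(\psi_n)\to\int v\zeta\varphi$.

A link $e,\tilde e$ is described by $e^-$, by $x_e$, and by one of countably many \emph{types}, which records the shapes and relative positions of the towers in its cell. For each type, let $G_n(x,h)=N(\psi_n(e)-\psi_n(\tilde e))$ if there is a link of this type with $e^-=h$ and $x_e=x$, and let $G_n=0$ otherwise. On compact subsets of $U$, the mean square of $G_n$ is bounded. By Lemma~\ref{lem:stat} and a diagonal argument, we may assume that for each type there is $G\in L^2(dx\,\mu_{p(x)})$ such that
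\[
N^{-2}\sum_x\alpha(x/N)\,\E\big[O(h(x+\cdot))\,G_n(x,h)\big]\longrightarrow\int_U\alpha(x)\,\E_{\mu_{p(x)}}\big[O\,G(x,\cdot)\big]\,dx
\]
for all $\alpha\in C_c(U)$ and all functions $O$ of finitely many increments.

The differences of $\psi_n$ sum to zero around every closed walk in the network. The presence of a walk of given shape is a local event. The local changes of $h$ along the walk preserve both $\PP$ and $\mu_{p(x)}$. So the same sums vanish for $G$. Hence, for almost every $x$, the functions $G(x,\cdot)$ are the differences of a cocycle $\psi_x$. Weak lower semicontinuity, applied to finitely many types at a time, gives
\[
\liminf\Q(\psi_n)\ge\int_U\En_{p(x)}(\psi_x)\,dx.
\]

On the event $\varrho(x)\le r$, the quantity $N\nabla\Phi_n(x)$ is a sum of boundedly many terms $G_n$ along a locally determined walk. The contribution of the complementary event is uniformly small as $r\to\infty$, by Lemma~\ref{lem:coercive}. So the mean of $\psi_x$ is $\nabla\varphi(x)$. Lemma~\ref{lem:hodge} now gives $\liminf\Q(\psi_n)\ge I(\varphi)$. In particular $\nabla\varphi\in L^2$, and $\varphi\in H^1_0(U)$ because $\partial U$ is Lipschitz.
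\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
The infimum in \eqref{eq:vA} can be taken over a countable set of local functions. We can thus find finitely many local $g_i$ and bounded measurable $\alpha_i$ such that
\begin{equation}\label{eq:recovery}
\int_U\En_{p(x)}\Big(\nabla\varphi(x)\cdot x_e+\sum_i\alpha_i(x)g_i\Big)dx<I(\varphi)+\varepsilon.
\end{equation}
By approximation in $L^2$, we may take $\alpha_i\in C_c^\infty(U)$. On inner moves, put
\[
\chi_n(e)=\varphi\Big(\frac{x_e}N\Big)+\frac1N\sum_i\alpha_i\Big(\frac{x_e}N\Big)g_i(e).
\]
Squares which are not inner contribute nothing to $\Q(\chi_n)$. Any other cell which is not inner contributes only if it contains a tower of length $cN$, so these cells are negligible by Lemma~\ref{lem:moments}. A commuting move changes $\chi_n(e)$ only if its tower comes within a bounded distance of $x_e$. So the energy at a site $x$ is $N^{-2}$ times a random variable with bounded moments. By Taylor's formula and Lemma~\ref{lem:stat}, $\Q(\chi_n)$ converges to the left side of \eqref{eq:recovery}. The convergence of $\tau(\chi_n)$ follows from \eqref{eq:lln}.
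\end{proof}

\section{Derivation of the local law}\label{sec:local}

It remains to prove Theorem~\ref{thm:local}. We show that $h$ nearly minimizes the surface tension with a power saving, that the surface tension has an explicit modulus of convexity, and that flat near-minimizers stay flat on much smaller scales. The notation of this section is independent of Sections~\ref{sub:towers} and~\ref{sub:net}.

\subsection{Counting height functions}\label{sub:count}

For $Rp\in\Z^2$, let $\mathcal T_R(p)$ be the set of height functions, modulo constants, with $h(x+R\mathbf e_i)=h(x)+Rp_i$. The \emph{surface tension} is $\sigma(p)=-\lim R^{-2}\log|\mathcal T_R(p)|$. It extends to a continuous convex function on $[0,1]^2$; see \cite{She05,LT24} and \cite[Section 2]{BO26}. For a profile on a square, write $E(f)=\int\sigma(\nabla f)$. We call $f$ \emph{$\tau$-minimal} if $E(f)\le E(g)+\tau$ for all profiles $g$ with the same boundary values.

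Let $f^s(x)$ be the average of $f$ over $x+[0,s]^2$. Its gradient is $C/s$-Lipschitz. To \emph{clamp} a profile to given boundary values means to take its median with the smallest and the largest extension of these values. If the profile has slack $\varepsilon$ and is within $t$ of the boundary values, clamping moves it by at most $t$, and only within distance $t/\varepsilon$ of the boundary.

Let $M_\ell(p,t)$ be the number of height functions on an $\ell\times\ell$ box, modulo constants, with $\osc(h-p\cdot x)\le t$.

\begin{lem}\label{lem:box}
For $p\in[\varepsilon,1-\varepsilon]^2$ and $t\ge\ell^{2/3}$, we have
\[
|\ell^{-2}\log M_\ell(p,t)+\sigma(p)|\le\frac{Ct}{\varepsilon\ell}.
\]
\end{lem}

\begin{proof}
By continuity we may take $p$ rational. Place boxes on a large torus, separated by corridors of width $Ct/\varepsilon$. Any configurations counted by $M_\ell$ in these boxes have a common extension in $\mathcal T_R(p)$. This gives the upper bound on $M_\ell$.

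For the lower bound, tile the torus by boxes. Concentration also holds on the torus. So for at least half of the elements of $\mathcal T_R(p)$, all but a fraction $C/\ell$ of the boxes have $\osc(h-p\cdot x)\le t/2$. Counting these elements box by box gives $-\sigma(p)\le\ell^{-2}\log M_\ell+C/\ell$.
\end{proof}

\begin{prop}\label{prop:var}
Let $\kappa=1/40$ and let $R$ be large. For any boundary condition on $B_R$, with probability at least $1-e^{-R}$ there is an $R^{2-\kappa}$-minimal profile on $B_R$ within $R^{1-\kappa}$ of $h$.
\end{prop}

\begin{proof}
Choose powers of two $t\asymp R^{1/4}$, $\ell\asymp R^{1/2}$, $s\asymp R^{2/3}$ and $\varepsilon\asymp R^{-1/12}$. Put $\gamma=\varepsilon^{1/3}$ and $\pi(x)=(x_1+x_2)/2$. All profiles are normalized to be $O(R)$ on $B_R$, and are extended to $\R^2$. Let $W(f,t')$ be the number of height functions on $B_R$ within $t'$ of $f$.

\emph{Averaging.} Let $h,h'$ be counted by $W(f,t')$ and $W(f',t')$, and put $Z=h'-h$. Choose $0\le j<t$ such that at most a fraction $1/t$ of the sites have $Z\equiv j$ modulo $t$. Fold $Z$ into $Y=j+\dist(Z-j,2t\Z)$. Then $Y\equiv Z$ modulo $2$, and the increments of $Y$ and $Z$ have the same absolute values. So $(h+h'\pm Y)/2$ are height functions within $t'+t$ of $(f+f')/2$. Along a path through all the sites, $Y$ determines the next value of $Z$ except when $Z\equiv j$ modulo $t$. Therefore
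\[
W(f,t')\,W(f',t')\le t(4t'+1)\,e^{CR^2/t}\,W\big(\tfrac12(f+f'),t'+t\big)^2.
\]
We apply this $O(\log R)$ times, to average the translates $f(\cdot+z)$ for $z\in[0,s)^2\cap\Z^2$, with total weight $1-\varepsilon$, and $\pi$, with weight $\varepsilon$. Such a translation changes $\log W$ by $O(Rs)$. We obtain
\[
\log W(f,t)\le\log W(g_f,R^{1/3})+C\varepsilon R^2,\qquad g_f=(1-\varepsilon)f^s+\varepsilon\pi.
\]
The profile $g_f$ has slack $\varepsilon/2$. On each $\ell\times\ell$ box, it is within $CR^{1/3}$ of its tangent plane at any point of the box. So Lemma~\ref{lem:box} gives
\begin{equation}\label{eq:countup}
\log W(f,t)\le-E(g_f)+C\varepsilon R^2.
\end{equation}

\emph{The partition function.} Let $b$ be the boundary condition and put $\phi=(1-\gamma)b+\gamma\pi$. By monotonicity, $h$ can be coupled to within $C\gamma R$ with square ice $\tilde h$ with boundary condition $\lfloor\phi\rfloor$. Let $u$ minimize $E$ with boundary values $\phi$. The profile $g=(1-\gamma)u+\gamma\phi$, extended by $\phi$, has slack at least $\varepsilon$. By convexity, $E(g^s)\le E(u)+C\gamma R^2$.

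Place $\ell\times\ell$ boxes at distance $CR^{1/3}/\varepsilon$ from each other and $Cs/\varepsilon$ from $\partial B_R$. In each box, take any configuration within $CR^{1/3}$ of a tangent plane of $g^s$. These have a common extension with boundary values $\lfloor\phi\rfloor$. By Lemma~\ref{lem:box}, the number of possible $\tilde h$ is at least $\exp(-E(u)-C\gamma R^2)$.

\emph{Conclusion.} There is a set of $\exp(CR^{3/2}\log R)$ profiles such that every $\tilde h$ is within $t$ of one of them, say $f$. By \eqref{eq:countup} and a union bound, with probability at least $1-e^{-R}$ we have $E(g_f)\le E(u)+C\gamma R^2$. The profile $(1-\gamma)g_f+\gamma\phi$ has slack $\gamma^2/2$ and is within $C\varepsilon R$ of $\phi$ on $\partial B_R$. Clamping it to $\phi$ changes it only in a layer of width $C\gamma R$. The result is $C\gamma R^2$-minimal and within $C\gamma R$ of $h$. Since $\gamma\asymp R^{-1/36}$, the proposition follows.
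\end{proof}

\subsection{A modulus of convexity}

Strict convexity of $\sigma$ is due to Sheffield \cite{She05}. The next proof makes his argument quantitative.

\begin{prop}\label{prop:convex}
Let $\varepsilon_0>0$. There is $C$ such that for all small $\eta>0$, all $p^-\in[\varepsilon_0,1-\varepsilon_0]^2$ and all $p^+\in[0,1]^2$ with $|p^+-p^-|\ge\eta$,
\[
\sigma(p^-)+\sigma(p^+)-2\sigma\Big(\frac{p^-+p^+}2\Big)\ge m(\eta):=e^{-C/\eta^2}.
\]
\end{prop}

\begin{proof}
For any convex function, the left side does not decrease as $p^+$ moves away from $p^-$ along a ray. So we may assume that $|p^+-p^-|=\eta$ and that $p^\pm$ are rational. By symmetry we may assume that $p^+_1-p^-_1\ge\eta/2$. Let $p$ be the midpoint, and let $R\to\infty$ through sufficiently divisible integers.

\emph{Folding.} Take $h^\pm\in\mathcal T_R(p^\pm)$ vanishing at $0$, and put $Z=h^+-h^-$. Let $C_j$ be the component of $\{Z>4j\}$ which contains a half-plane. Sites adjacent to $C_j$ from outside have $Z=4j$. So $J(x)=\max\{j:x\in C_j\}$ changes by at most $1$ along each edge. Put
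\[
Y=\begin{cases}Z-4J,&J\text{ even},\\4(J+1)-Z,&J\text{ odd},\end{cases}\qquad g^\pm=\frac{h^++h^-\pm Y}2.
\]
Then $Y$ is periodic, $Y\equiv Z$ modulo $2$, and the increments of $Y$ and $Z$ have the same absolute values. Hence $g^\pm\in\mathcal T_R(p)$.

This map is at most $e^{CR}$-to-one. Indeed, suppose that we know $Y$, and also $J$ on the boundary of a fundamental square. A site outside $C_{j+1}$ and adjacent to $C_j$ fails to belong to $C_j$ exactly when $Y=0$, for even $j$, or $Y=4$, for odd $j$. So we recover the sets $C_j$ by descending induction.

Let $\mathcal U=\{Y>0\}$. On a horizontal line, let $x_j$ be the leftmost site of $C_j$. The sites $x_j$ with $j$ odd have density at least $\eta/16$. They lie in different components of $\mathcal U$, since $Y=0$ just outside $C_{j+1}$. These components are infinite. Otherwise a circuit in $\{Y\le0\}$, with diagonal steps allowed, would surround $x_j$. It would meet both $C_j$ and its complement, and so pass within distance $2$ of a site with $Y=4$.

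Put $L'=\lceil100/\eta\rceil$. It follows that for a fraction at least $4/L'$ of the sites $x$, the box $x+B_{L'}$ meets three infinite components of $\mathcal U$. Let $L$ be a large multiple of $L'$. Call $x$ \emph{loose} if
\[
g^+(x)-g^+(y)\le\|x-y\|_+-4L'\qquad\text{for all sites }y\in x+\partial B_L.
\]
On any box, $\osc Y\le2\osc Z+16$. So $x$ is loose if both $h^\pm$ are within $cL$ of planes of slopes $p^\pm$ on $x+B_L$. By concentration, this fails with probability at most $CL^2e^{-cL}$. Thus for at least half of the pairs $h^\pm$, the image has the following property: a fraction $3/L'$ of the sites are loose and see three infinite components.

\emph{This property is unlikely.} Let $g^\pm$ be independent and uniform in $\mathcal T_R(p)$, with $g^+(0)-g^-(0)$ fixed to one of its $O(R)$ possible values. Put $\mathcal U=\{g^+>g^-\}$. Condition on the heights on a grid of spacing $R_1$ through the origin, so that the grid squares become independent. Fix one square $\Pi$. Call $x$ \emph{ready} if it is loose, $x+B_L\subset\Pi$, and $x+B_{L'}$ meets three components of $\mathcal U\cap\Pi$ which reach $\partial\Pi$.

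If $x$ is ready, replace $g^+$ in $\Pi$ by $\max(g^+,k)$, where $k(y)=g^+(x)+4L'-\|x-y\|_+$. The functions $k-g^\pm$ do not decrease along shortest paths towards $x$. So nothing changes outside the interior of $x+B_L$. Moreover $\mathcal U$ is enlarged by the connected set $G=\{k>g^-\}\cap(x+B_L)$, which contains $x+B_{L'}$.

After this change $x$ is a \emph{trifurcation}. By this we mean that removing some connected subset of $\mathcal U\cap(x+B_L)$ from $\mathcal U\cap\Pi$ leaves three components which are adjacent to it and reach $\partial\Pi$. The counting argument of Burton and Keane \cite{BK89}, applied to disjoint boxes after contracting these subsets, shows that $\Pi$ has at most $CL^2R_1$ trifurcations. The change is at most $e^{CL^2}$-to-one. So the expected number of ready sites in $\Pi$ is at most $e^{CL^2}R_1$.

Take $R_1\asymp e^{C'L^2}$ with $C'$ large. Then $\Pi$ has $R_1^2/L'$ ready sites with probability at most $e^{-2L'}$. The property above forces this to happen in a fraction $1/L'$ of the squares. So the property has probability at most $e^{-R^2/R_1^2}$. We conclude that
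\[
|\mathcal T_R(p^-)|\,|\mathcal T_R(p^+)|\le e^{CR-R^2/R_1^2}\,|\mathcal T_R(p)|^2,
\]
which gives the proposition.
\end{proof}

\subsection{Propagation of flatness}

Write $K_\eta$ for the closed $\eta$-neighborhood of $K$. If $u$ is $(K,t)$-flat, then $\bar u(x)=\inf_y(u(y)+\max_{p\in K}p\cdot(x-y))$ is defined on $\R^2$, has gradient in $K$, and satisfies $u-t\le\bar u\le u$. In this subsection $K\subset[\varepsilon_0,1-\varepsilon_0]^2$, and constants may depend on $\varepsilon_0$.

\begin{lem}\label{lem:degree}
Let $F$ be real analytic on $\R^2$ with $\nabla^2F>0$, with $F\ge-C_1$ everywhere and $F\le C_1$ on $[0,1]^2$. Let $\dist(p,K)=\eta\le\varepsilon_0/4$, and suppose that $(\nabla F(q)-\nabla F(p))\cdot(q-p)\ge m$ for all $q\in K$, where $0<m\le1$. Let $u$ be a smooth solution of $\Div\nabla F(\nabla u)=0$ on the closed unit disc. Suppose that $u$ is $(K,t)$-flat and that $\nabla u\in K$ outside a set of area $t$. If $t\le cm\eta^3$, where $c$ depends only on $\varepsilon_0$ and $C_1$, then $\nabla u(0)\ne p$.
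\end{lem}

\begin{proof}
Put
\[
w=u-u(0)-p\cdot x,\qquad S=\nabla F(\nabla u)-\nabla F(p),\qquad J=S\cdot\nabla w\ge0.
\]
The field $S$ is divergence free, so $S=(\partial_2w^*,-\partial_1w^*)$ for some $w^*$. The map $(w,w^*)$ has Jacobian $J$. We will bound its degree.

Let $\delta=\varepsilon_0/4$. For $q'\in K_{2\delta}$ and any $q$, convexity between $q$ and $q'+\delta\nabla F(q)/|\nabla F(q)|$ gives
\[
\nabla F(q)\cdot(q-q')\ge\delta|\nabla F(q)|+F(q)-C_1.
\]
Test the equation with the positive part of $u-\bar u-\delta(|x|^2-\frac12)$, which has compact support. This gives $\int_{|x|<0.7}|S|\le C$. The same inequality with $q'=p$ gives $J\ge\delta|S|-C$. Testing with a cutoff times $[w]_s$ gives
\begin{equation}\label{eq:flux}
\int_{|x|<1/2,\ |w|<s}J\le Cs\qquad\text{for all }s>0.
\end{equation}

Rotate the coordinates so that $q_1-p_1\ge\eta$ on $K$. By flatness, $|w(x)-w(y)|\le2|x-y|+t$, and $w$ increases along horizontal lines at rate at least $\eta$, up to the error $t$. Let $b=\eta/100$ and $\Pi=[-\frac14,\frac14]\times[-4b,4b]$. Then $w\ge\eta/8$ on the right side of $\Pi$ and $w\le-\eta/8$ on the left side.

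Take $s=c_1m\eta^2$ with $c_1$ small, and assume that $t\le bs/4$. On the horizontal line at height $y$ in $\Pi$, let $I_y$ be the smallest interval containing $\{|w|\le s\}$. It has length at most $3s/\eta$, and $|w|\le2s$ on it. By \eqref{eq:flux}, $\int dy\int_{I_y}|S|\le Cs$. We can thus choose $y_1,y_2,y_3,y_4$ in $[-4b,-3b]$, $[-2b,-b]$, $[b,2b]$, $[3b,4b]$ respectively, with $\int_{I_{y_i}}|S|\le Cs/b$.

Let $z\in I_{y_1}$ and $z'\in I_{y_2}$. Apply the divergence theorem to $[w]_sS$ on the part $\Pi'$ of $\Pi$ between these two lines. On $\partial\Pi'$ we have $[w]_s=s$ to the right of the two intervals and $[w]_s=-s$ to their left. So
\[
w^*(z')-w^*(z)\ge\frac1{2s}\int_{\Pi'\cap\{|w|<s\}}J-\frac{Cs}b.
\]
The domain of integration has area at least $bs/2$, and $J\ge m$ outside a set of area $t$. The right side is therefore at least $mb/8-Cs/b$, which is positive for small $c_1$. Thus $w^*$ takes disjoint sets of values on $I_{y_1}$ and $I_{y_2}$. The same holds for $I_{y_3}$ and $I_{y_4}$.

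Choose one line from each pair so that $w^*\ne w^*(0)$ on its interval. These two lines cut out of $\Pi$ a rectangle containing $0$. On its boundary, $w$ vanishes only in the two intervals, and $w^*-w^*(0)$ has a constant sign on each of them. Hence the degree of $(w,w^*)$ on this rectangle at the value $(0,w^*(0))$ is at most $1$.

Suppose that $\nabla u(0)=p$. The function $w$ is analytic and not constant. Its lowest Taylor term $P$ has degree $k\ge2$ and satisfies $\Div(\nabla^2F(p)\nabla P)=0$. Also $S=\nabla^2F(p)\nabla P+O(|x|^k)$. So, after linear changes of variables, $(w,w^*-w^*(0))$ is $z\mapsto z^k+O(|z|^{k+1})$. Nearby regular values have at least two preimages. All preimages count positively because $J\ge0$. This contradicts the bound on the degree.
\end{proof}

\begin{prop}\label{prop:improve}
Let $0<\tau\le t$ with $t$ small. Let $f$ be a $\tau$-minimal profile which is $(K,t)$-flat on $B_1$. Then $f$ is $(K_\rho,\tau^{1/3})$-flat on $B_{1/4}$, where $\rho=C(\log1/t)^{-1/2}$.
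\end{prop}

\begin{proof}
We use the following observation twice. If a profile on a bounded square has gradient in a convex set $K'$ outside a set of area $a$, then it is $(K',C\sqrt a)$-flat. This follows by averaging an increment over parallel segments within distance $\sqrt a$.

Define $\eta$ by $m(\eta)=t^{1/100}$, and put $s=\sqrt t$. Since $f$ is within $t$ of $\bar f$, the average $f^s$ has gradient in $K_{Cs}$ on $[-1,1-s]^2$. Extend it with gradient in the same set, and clamp it to the boundary values of $f$. By convexity, the resulting profile $g$ is $Cs$-minimal. Its gradient is in $K_\eta$ outside a set of area $Cs$.

Let $F_j$ be obtained from $q\mapsto\min_{q'\in[0,1]^2}(\sigma(q')+j|q-q'|^2)$ by convolving with a very narrow Gaussian and adding $|q|^2/j$. It is analytic and uniformly convex with bounded Hessian, and $F_j\to\sigma$ uniformly on $[0,1]^2$. Let $u_j$ minimize $E_j(u)=\int F_j(\nabla u)$ with the boundary values of $f$. These functions are smooth inside $B_1$ and bounded in $H^1$. Along a subsequence they converge weakly to a profile $u$ which minimizes $E$, and $E_j(u_j)\to E(u)$. The convergence is locally uniform, by the maximum principle and the Courant--Lebesgue lemma.

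For large $j$, Proposition~\ref{prop:convex} holds for $F_j$ and all $p^+\in\R^2$, with the constant $m(\eta)/2$. By minimality,
\[
E_j(g)+E_j(u_j)-2E_j\Big(\frac{g+u_j}2\Big)\le E_j(g)-E_j(u_j)\le Cs.
\]
Hence $\nabla u_j\in K_{2\eta}$ outside a set of area $Cs/m(\eta)\le t^{1/3}$. The same argument applies to $u$. So $u$ is $(K_{2\eta},Ct^{1/6})$-flat, and so is $u_j$ on $B_{3/4}$ for large $j$.

Apply Lemma~\ref{lem:degree}, rescaled, to $K_{2\eta}$ on the discs of radius $1/2$ centered in $B_{1/4}$. It shows that $\nabla u_j$ avoids $\partial K_{3\eta}$ on $B_{1/4}$. By connectedness, $\nabla u_j\in K_{3\eta}$ on $B_{1/4}$, and the same follows for $\nabla u$.

Finally, use the midpoint inequality for $u$ and $f$. It shows that $\nabla f\in K_{4\eta}$ on $B_{1/4}$, outside a set of area $\tau/m(\eta)\le\tau^{0.99}$. The observation gives the result with $\rho=4\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
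By increasing $C$ we may assume that $\ell$ is large. By taking $\varepsilon\le\delta/4$ we may assume that $\ell\le R/4$. Let $R_0=R$ and $R_{j+1}=\lceil R_j^{1-\kappa/6}\rceil$, and let $k$ be the last index with $R_k\ge4\ell$. Except with probability $Ce^{-\ell}$, the conclusion of Proposition~\ref{prop:var} holds on $B_{R_j}$ for every $j\le k$. We work on this event.

Put $t_0=\varepsilon$ and $t_{j+1}=3R_j^{-\kappa/6}$. Suppose that $h$ is $(K_{\rho_j},t_jR_j)$-flat on $B_{R_j}$, with $\rho_j\le\varepsilon_0/2$. For $j=0$ and $\rho_0=0$ this is the hypothesis. Apply Proposition~\ref{prop:improve} to the rescaled near-minimizer, with $\tau=R_j^{-\kappa}$ and $t=3t_j$. We find that $h$ is $(K_{\rho_{j+1}},t_{j+1}R_{j+1})$-flat on $B_{R_j/4}$, where
\[
\rho_{j+1}=\rho_j+C(\log1/t_j)^{-1/2}.
\]
The numbers $\log R_j$ decrease geometrically. So for all $j\le k+1$,
\[
\rho_j\le C(\log1/\varepsilon)^{-1/2}+C(\log\ell)^{-1/2}.
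\]
This is at most $\min(\delta/6,\varepsilon_0/2)$ for small $\varepsilon$ and large $\ell$, so the induction continues up to $j=k$. Since $B_\ell\subset B_{R_k/4}$ and $t_{k+1}R_{k+1}\le4\ell t_{k+1}\le\delta\ell/2$, the function $h$ is $(K,\delta\ell)$-flat on $B_\ell$.
\end{proof}

\end{document}
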